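# A Tight Round Lower Bound for Black-Box Concurrent Zero Knowledge

Claude

*Autonomous unpublished manuscript*

## Abstract

In concurrent zero knowledge, a verifier runs many sessions of a proof and interleaves them as it pleases. How many rounds does this require when the simulator treats the verifier as a black box? Canetti, Kilian, Petrank and Rosen rule out $o(\log n/\log\log n)$ rounds for languages outside BPP. Prabhakaran, Rosen and Sahai show that any $\omega(\log n)$ number of rounds suffices for NP. We close this gap. We prove that $o(\log n)$ rounds are impossible outside BPP. If the simulator's running time is a fixed polynomial in $n$ and the number of sessions, as in the known upper bound, then $O(\log n)$ rounds are impossible too. Both results follow from a trade-off between rounds, sessions and simulation time. They are unconditional, and cover arguments and expected polynomial-time simulators. Our verifier adapts the geometric draws that Cooper, Oesterheld and Conitzer use for programs that simulate one another.

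## 1 Introduction

Consider a prover who proves the same statement in many sessions, all controlled by one verifier (Dwork, Naor and Sahai 1998). To show that the verifier learns nothing, we must simulate its view. A black-box simulator does this by *rewinding*. It replays a *slot* of a session, i.e., the stretch between a prover message and the verifier's response, until it has seen responses to two different messages. But the verifier may place other sessions inside the slot. These must be simulated again in every replay, which calls for further replays.

Extra rounds give the simulator more slots to choose from. Prabhakaran, Rosen and Sahai (2002) show that $\omega(\log n)$ rounds are enough. Canetti et al. (2002) show that $o(\log n/\log\log n)$ rounds are not. To our knowledge, neither bound has been improved since. The following rough calculation shows where the factor of $\log\log n$ comes from.

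**Example 1.** Let $N$ sessions of a $k$-round protocol advance in lockstep, and fill each of their $k$ slots with a smaller schedule of the same kind. By aborting sessions at random, the verifier can force about $N^{1/k}$ replays of a slot. Using polynomially many sessions, it can nest this construction to depth about $\log N/\log k$. The total cost is about $N^{\log N/(k\log k)}$, which becomes polynomial at $k\approx\log N/\log\log N$.

The factor $N^{1/k}$ is essentially optimal for sessions in lockstep (Chung, Pass and Tseng 2012), because the simulator can spread its effort over $k$ disjoint slots. We therefore ask: is there a schedule in which spreading the effort does not help?

**Contributions.** Our approach has a parallel in work on program equilibrium. Cooper, Oesterheld and Conitzer (2024) construct programs that read a geometrically distributed *time step* off a random tape and then simulate one another at all earlier time steps. The resulting call tree grows exponentially with the time step. Their programs avoid this cost by sharing randomness, which lets repeated calls be memoised. We adapt their geometric draw as one of three ingredients that we turn against a zero-knowledge simulator:

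- A slot at time step $d$ lasts $2^d$ units, and each session passes through strictly decreasing time steps. We include all such sequences, so that the slots nest like the calls in that tree.
- Each slot has a hidden geometric level $\lambda$, and is answered with probability $2^{-\lambda}$. Whatever number of replays the simulator chooses, some sessions will have needed more.
- Every replay receives fresh randomness, so the work inside it cannot be memoised.

We first define this verifier (Section 3). We then show that a block with $4^k$ places for smaller schedules forces $N^{\Omega(1)}$ executions of those schedules (Section 4). Such blocks can be nested to depth $\Omega(\log N/k)$, which removes the factor $\log k$ from Example 1.

Finally, we derive our lower bounds (Section 5). Outside BPP, there are no protocols with $o(\log n)$ rounds. There are also none with $O(\log n)$ rounds whose simulation time is a fixed polynomial in the input length and the number of sessions. The latter result matches the known upper bound exactly.

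## 2 Background and Preliminaries

Logarithms are to base 2, and $[a]=\{1,\dots,a\}$. The common input is $x$, and $n=|x|$. The parameters $k$, $M$ and $T$ below are positive, polynomially bounded integer functions of $n$, computable in time polynomial in $n$.

**Interactive protocols.** A *$k$-round protocol* $(P,V)$ for a language $L$ has messages $v_0,p_1,v_1,\dots,v_{k-1},p_k$, each of a fixed polynomial length. The verifier runs in polynomial time. With random tape $r$, it sends $v_i=V(x,r;p_1,\dots,p_i)$ for $0\le i<k$. Its decision is $V(x,r;p_1,\dots,p_k)$.

For $x\in L$, the honest prover is accepted except with negligible probability. For $x\notin L$, every polynomial-time prover is accepted with negligible probability. This covers both proofs and arguments.

**Concurrent verifiers.** An *$M$-session verifier* is a deterministic circuit that interacts with at most $M$ independent copies of $P$ on input $x$. At each step it sends a message in a session of its choice, and that copy replies. It may abort a session by sending $\bot$, to which the prover returns a dummy string. It may also stop altogether. Its *view* is the list of prover messages.

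**Black-box simulation.** A simulator has oracle access to the verifier's next-message function. An oracle call counts as one step.

**Definition 1.** An *$M$-session simulator with time $T$* is a probabilistic oracle machine $\mathrm{Sim}$ with the following properties, for every sequence of inputs in $L$ and every polynomial-size family of $M$-session verifiers:

1. Its expected running time is at most $T(n)$ for all large $n$.
2. Its output is indistinguishable from the verifier's view by polynomial-size circuits.

A protocol is *black-box concurrent zero knowledge* if for every polynomial $M$ it has an $M$-session simulator with some polynomial time $T$. It has *fixed-degree simulation* if there is a constant $c$ such that we may take $T=(nM)^c$ for every polynomial $M$.

The known bounds are as follows. We use Theorem 2 only to show that our result is tight, and do not use Theorem 1.

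**Theorem 1** (Canetti et al. 2002). *If $L$ has a black-box concurrent zero-knowledge protocol with $o(\log n/\log\log n)$ rounds, then $L\in\mathrm{BPP}$.*

**Theorem 2** (Prabhakaran, Rosen and Sahai 2002). *Suppose that two-message perfectly hiding commitment schemes exist. For every $k=\omega(\log n)$, every language in NP has a black-box concurrent zero-knowledge proof with $O(k)$ rounds and fixed-degree simulation.*

## 3 A Verifier with Hidden Geometric Levels

Fix a $k$-round protocol and an efficiently computable integer $h=h(n)\ge14$. Set
$$m=4^k,\qquad \theta=4^h,\qquad S=m^h=\theta^k,\qquad K=S^6,\qquad \Lambda=2\log S.$$
We assume throughout that $S$ is polynomially bounded in $n$.

**Blocks.** In an *exchange*, the verifier sends a batch of messages belonging to different sessions, and the prover answers each of them. The batch may be empty.

A *block* of height $0$ contains nothing. A block of height $\ell\ge1$ has $m$ exchanges of its own, at *times* $0,\dots,m-1$. Each of these is followed by a *sub-block* of height $\ell-1$. A block of height $\ell$ thus contains $R_\ell$ exchanges in total, where $R_0=0$ and $R_\ell=m(1+R_{\ell-1})$.

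Our schedule is one block of height $h$. Write $R=R_h$, and note that $R+1\le2S$.

The *offset* of a block is the number of exchanges preceding it. Each of $0,\dots,R$ is the offset of exactly one block. For a block of height $\ell\geq 1$ and offset $\sigma$, put
$$b_t=\sigma+t(R_{\ell-1}+1)\qquad(0\le t\le m).$$
For $t<m$, its own exchange at time $t$ is exchange number $b_t+1$ of the schedule. The block ends after exchange number $b_m$.

**Sessions.** A *shape* $\tau$ is a sequence of time steps
$$2k>d_1>d_2>\dots>d_k\ge0.$$
Its *times* are $t_0=0$ and $t_i=t_{i-1}+2^{d_i}$. Note that $t_k<m$.

Every block of positive height has $K$ sessions of each shape, named $(\tau,j)$ for $j\in[K]$. In such a session, $v_i$ and $p_{i+1}$ are sent in the block's exchange at time $t_i$, for $0\le i<k$. The decision is evaluated at time $t_k$. Hence the session's $i$th slot contains $2^{d_i}$ sub-blocks.

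**Example 2.** For $k=2$, the six shapes are as follows.

| $(d_1,d_2)$ | $(3,2)$ | $(3,1)$ | $(3,0)$ | $(2,1)$ | $(2,0)$ | $(1,0)$ |
|---|---|---|---|---|---|---|
| First slot | $[0,8)$ | $[0,8)$ | $[0,8)$ | $[0,4)$ | $[0,4)$ | $[0,2)$ |
| Second slot | $[8,12)$ | $[8,10)$ | $[8,9)$ | $[4,6)$ | $[4,5)$ | $[2,3)$ |

Suppose that a simulator plays every first slot $g$ times and every second slot $g$ times. The second slot $[4,6)$ lies inside the first slot $[0,8)$. So the sub-block at time 4 is played $g^2$ times, whereas in Example 1 it would be played only $g$ times.

**Our verifier.** A *node* of length $s$ is a list of prover replies for the first $s$ exchanges. For a string $z\in\{0,1\}^\Lambda$, let its *level* $\operatorname{lev}(z)$ be its number of leading zeros. If $z$ is uniform and $0\le\lambda\le\Lambda$, then
$$\Pr[\operatorname{lev}(z)\ge\lambda]=2^{-\lambda},\qquad \Pr[\operatorname{lev}(z)=\lambda]\ge2^{-\lambda-1}.\tag{1}$$

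The verifier $V_f$ is specified by a function $f$ on nodes. For every session name $(\tau,j)$, the value $f(y)$ contains a tape $r_{\tau,j}(y)$ for $V$, and strings
$$w^1_{\tau,j}(y),\dots,w^k_{\tau,j}(y),\ z_{\tau,j}(y)\in\{0,1\}^\Lambda.$$

> **Algorithm 1: The answer of $V_f$ to a node $y$**
>
> 1. If $V_f$ answers a proper prefix of $y$ with **halt**, return **halt**. Otherwise, if $y$ has length $R$, return **done**.
> 2. Find the block that owns the next exchange. Let $t$ be the time of that exchange, and let $\rho$ be the prefix of $y$ whose length is the block's offset.
> 3. For each session $(\tau,j)$ of this block such that $t=t_i$ for some $i\in\{0,\dots,k\}$:
>    - For $a\in[i]$, let $u_a$ be the prefix of $y$ of length $b_{t_{a-1}}+1$, and let $p_a$ be the session's $a$th prover message in $y$.
>    - Say that the session *passes* at $u_a$ if $\operatorname{lev}(z_{\tau,j}(u_a))\ge\operatorname{lev}(w^a_{\tau,j}(\rho))$. It is *awake* if it passes at all of $u_1,\dots,u_i$.
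>    - If $i<k$, its message is $V(x,r_{\tau,j}(\rho);p_1,\dots,p_i)$ when it is awake, and $\bot$ otherwise.
>    - If $i=k$, it is awake, and $V(x,r_{\tau,j}(\rho);p_1,\dots,p_k)$ rejects, return **halt**.
> 4. Return the batch of messages.

The levels of the strings $w^a$ are the hidden levels of the session's slots. They are fixed when the block starts. The string $z$ is drawn again whenever a slot is opened with a new transcript.

Batches are only a notational convenience. The actual verifier computes a batch, sends its messages one at a time, and collects the replies before computing the next batch. A query to its next-message function can therefore be answered with one query to Algorithm 1, namely the longest node that the queried history determines. Malformed histories are answered with **halt**.

**Lemma 1.** *The verifier $V_f$ uses at most $S^7$ sessions. If $x\in L$ and $f$ is uniformly random, then its interaction with the honest prover ends with **done**, except with negligible probability.*

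*Proof.* See Appendix A.1.

## 4 The Cost of Finishing the Schedule

We now consider any probabilistic polynomial-time algorithm $\mathcal A$ with input $x$ and oracle $V_f$, where $f$ is uniformly random. Call $\mathcal A$ *orderly* if it queries a node only after all of that node's proper prefixes, and never extends a node that was answered with **halt**.

Let $\mathcal Q$ be the set of nodes that it queries. Say that $\mathcal A$ *finishes* if $\mathcal Q$ contains a node of length $R$.

**Theorem 3.** *Suppose that $\mathcal A$ is orderly and that always $|\mathcal Q|\le Q$, where $Q=Q(n)\le S^h$ is polynomially bounded and efficiently computable. Then on inputs $x\notin L$, it finishes with probability at most $1/100+\operatorname{negl}(n)$.*

*Proof.* See Appendix A.2.

The proof has four steps, which we describe below.

**Runs and anchors.** A *run* of a block is a node of $\mathcal Q$ whose length is the block's offset. It is *finished* if some node of $\mathcal Q$ extends it to the end of the block. We count a node as an extension of itself, so runs of height $0$ are always finished.

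Fix a run $\rho$ of positive height. An *anchor of $\rho$ at time $t$*, for $0\le t<m$, is a node of $\mathcal Q$ of length $b_t+1$ that extends $\rho$. A node *reaches* time $t$ if it has an extension in $\mathcal Q$ of length $b_t$. An anchor at time $t$ is itself a run of the sub-block that follows, and is finished exactly when it reaches $t+1$.

First, the algorithm cannot afford to replay many sub-blocks in every run.

**Lemma 2.** *If $\mathcal A$ finishes, then some finished run of positive height has at most $S$ finished anchors.*

*Proof.* See Appendix A.2.

**Thin paths.** Given a run $\rho$ and a shape $\tau$, define the *$\tau$-tree of $\rho$* as follows. Its root is $\rho$. For $i\in[k]$, its vertices at depth $i$ are the anchors at time $t_{i-1}$ that reach $t_i$. The parent of a vertex is its prefix at the preceding depth. These vertices are the attempts at slot $i$ that $\mathcal A$ carried to the end of the slot.

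A path $\rho=u_0,u_1,\dots,u_k$ in this tree is *thin* if
$$g_1g_2\cdots g_k\le S^2,$$
where $g_i$ is the number of children of $u_{i-1}$.

**Lemma 3.** *Let $\rho$ be a finished run of positive height with at most $S$ finished anchors. Then, for some shape $\tau$, the $\tau$-tree of $\rho$ has a thin path whose last vertex reaches $t_k+1$.*

*Proof.* See Appendix A.2.

This is the main new step. The idea is to choose the time steps one at a time, keeping a window of times that remain available. We try to use the first half of the window as the next slot. If many more attempts reach the middle of the window than its end, we halve the window and try again. Each such halving multiplies the number of competing attempts by more than $\theta$. Since we continue inside the cheapest attempt, our budget of finished anchors shrinks by the same factor. The budget starts at $\theta^k$, so there are at most $k$ extra halvings. This is why $2k$ time steps suffice.

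**Isolated sessions.** Say that a vertex of the $\tau$-tree, other than the root, is *good for $j$* if session $(\tau,j)$ passes at it and at all its ancestors other than the root. The session is *isolated along* $u_1,\dots,u_k$ if these are the only vertices that are good for $j$, and all of them are good. In that case, rewinding has never produced responses to two different attempts at a slot of this session.

**Lemma 4.** *With probability at least $99/100$, every thin path, in every $\tau$-tree of every run, has a session that is isolated along it.*

*Proof.* See Appendix A.2.

Here we use the geometric levels. For any $g$, the level of a slot is about $\log g$ with probability about $1/g$. Given this, a specified one of $g$ attempts is the only one to pass with probability about $1/g$. Along a thin path, the product of these probabilities is inverse polynomial in $S$.

Finally, an isolated session is no easier to win than a real one. Call it *accepted* if $V$, with tape $r_{\tau,j}(\rho)$, accepts the session's prover messages in $u_k$.

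**Lemma 5.** *On inputs $x\notin L$, the probability that some run has an accepted isolated session is negligible.*

*Proof.* See Appendix A.2.

## 5 Lower Bounds on the Number of Rounds

On inputs in $L$, a simulator must finish the schedule, since the honest prover does. Together with Theorem 3, this gives our trade-off.

**Theorem 4.** *Suppose that a $k$-round protocol for $L$ has an $M$-session simulator with time $T$, where for all large $n$,*
$$2\le M\le T\le M^{(\log M)/(200k)}.$$
*Then $L\in\mathrm{BPP}$.*

*Proof.* See Appendix A.3.

We obtain the following strengthening of Theorem 1.

**Corollary 1.** *If $L$ has a black-box concurrent zero-knowledge protocol with $o(\log n)$ rounds, then $L\in\mathrm{BPP}$. This holds even if polynomial-time simulation is required only for $\lceil n^\delta\rceil$ sessions, for a fixed rational $\delta>0$.*

With fixed-degree simulation, we also exclude logarithmically many rounds.

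**Corollary 2.** *If $L$ has a black-box concurrent zero-knowledge protocol with $O(\log n)$ rounds and fixed-degree simulation, then $L\in\mathrm{BPP}$.*

In combination with Theorem 2, this determines the round complexity.

**Corollary 3.** *Suppose that two-message perfectly hiding commitment schemes exist and that $\mathrm{NP}\not\subseteq\mathrm{BPP}$. Let $k(n)/\log n$ tend to a limit in $[0,\infty]$. Then the following are equivalent:*

1. *Every language in NP has a black-box concurrent zero-knowledge protocol with $O(k)$ rounds and fixed-degree simulation.*
2. *$k=\omega(\log n)$.*

*Proofs.* See Appendix A.3.

Our results leave one boundary case undecided: $k=\Theta(\log n)$, with a simulator whose degree may depend arbitrarily on the number of sessions. Theorem 4 still restricts such a simulator. If $L\notin\mathrm{BPP}$ and $k\le a\log n$, then for integers $a\geq 1$ and $b\ge200a$, there is no $n^b$-session simulator with time $\lfloor n^{b^2/(200a)}\rfloor$.

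## 6 Related Work

Our work is closest to that of Canetti et al. (2002), which follows lower bounds for four messages (Kilian, Petrank and Rackoff 1998) and seven messages (Rosen 2000). We inherit their framework: a recursive schedule, blocks with many sessions, random aborts, and a session that the simulator completes without rewinding it successfully. Deriving the verifier's coins from a hash of the transcript, and turning the simulator into a cheating prover, go back to Goldreich and Krawczyk (1996). Lemma 5 is a version of this standard reduction.

Chung, Pass and Tseng (2012) reprove Theorem 1 by amplifying a query lower bound for parallel sessions through nesting. Lemma 2 plays the role of their amplification step. Our improvement lies in the block being nested. In these earlier proofs, the sessions of a block share their slots. Ours have different, nested slots and hidden abort rates, which we analyse in Lemmas 3 and 4.

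The geometric draws are adapted from Cooper, Oesterheld and Conitzer (2024), who build on Oesterheld (2019), and our decreasing time steps resemble theirs. They use these devices to make mutual simulation halt efficiently, and do not consider zero knowledge. We use none of their theorems.

On the positive side, Richardson and Kilian (1999) achieve $n^\epsilon$ rounds, and Kilian and Petrank (2001) achieve polylogarithmically many. The latter introduce a simulator that recursively halves the schedule, which Theorem 2 also uses and which our shapes resemble. This simulator has quadratic overhead; Pandey et al. (2008) reduce the overhead further.

Fewer rounds are possible outside Definition 1. Pass and Venkitasubramaniam (2008) obtain constantly many with quasi-polynomial simulation. Non-black-box simulation gives constantly many for bounded concurrency (Barak 2001), and for unbounded concurrency under assumptions that include indistinguishability obfuscation (Chung, Lin and Pass 2015).

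## 7 Conclusion

The previous lower bound for black-box concurrent zero knowledge lost a factor of $\log\log n$ because a simulator could divide its replays among disjoint slots. We gave sessions decreasing time steps, so that these replays multiply, and hidden geometric levels, so that a small product of replay counts leaves some session isolated. This rules out $o(\log n)$ rounds in general, and $O(\log n)$ rounds with fixed-degree simulation. The protocol of Prabhakaran, Rosen and Sahai is therefore round-optimal among protocols with simulators of that kind.

## Appendix A: Proofs

### A.1 Proofs for Section 3

**Proof of Lemma 1.** There are $\binom{2k}{k}\le m/2$ shapes, and $1+m+\dots+m^{h-1}\le2m^{h-1}$ blocks of positive height. Hence there are at most $m^hK=S^7$ sessions.

In the real interaction, each block starts at a different node. Its sessions therefore receive uniform tapes, independent of the coins of their copies of $P$. While a session is awake, it is an honest execution of $(P,V)$. It can cause **halt** only if the complete honest execution with these coins rejects. A union bound over the polynomially many sessions gives the result. ∎

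### A.2 Proofs for Section 4

**Proof of Lemma 2.** Suppose that every finished run of positive height has more than $S$ finished anchors. Let $N_\ell$ be the number of finished runs of height $\ell$. Since $\mathcal A$ finishes, $N_h=1$.

The finished anchors of a run of height $\ell$ are finished runs of height $\ell-1$. Distinct runs of height $\ell$ have disjoint sets of anchors: the length of an anchor determines the block, and its prefix then determines the run. Thus $N_{\ell-1}>SN_\ell$ for each $\ell\in[h]$. This gives $|\mathcal Q|\ge N_0>S^h\ge Q$, a contradiction. ∎

**Proof of Lemma 3.** All anchors in this proof are anchors of $\rho$. Put $u_0=\rho$, $t_0=0$ and $d_0=2k$. For $i=1,\dots,k$ we will choose:

- an integer $d_i$ with $0\le d_i<d_{i-1}$, which determines $t_i=t_{i-1}+2^{d_i}$;
- an anchor $u_i$ at time $t_{i-1}$ that extends $u_{i-1}$;
- a positive integer $H_i$.

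Let $I_i=[t_i,t_i+2^{d_i})$. Let $s_i$ be the number of finished anchors that extend $u_i$ and have their time in $I_i$. We maintain the following properties:

(a) $I_i\subseteq[0,m)$, and $u_i$ reaches $t_i+2^{d_i}$.

(b) $s_iH_1\cdots H_i\le S$.

(c) $H_1\cdots H_i\ge\theta^{\,2k-d_i-i}$.

These hold for $i=0$ by the assumptions on $\rho$. Suppose that they hold for $i-1$, where $i\le k$. By (b), (c) and $S=\theta^k$,
$$s_{i-1}\le\theta^{\,d_{i-1}-k+i-1}<\theta^{\,d_{i-1}}.\tag{2}$$

*Choosing the time step.* For $0\le d\le d_{i-1}$, let $G(d)$ be the number of anchors at time $t_{i-1}$ that extend $u_{i-1}$ and reach $t_{i-1}+2^d$. Since $\mathcal Q$ is closed under prefixes, (a) gives $G(d_{i-1})\ge1$. The anchors counted by $G(0)$ are finished, so $G(0)\le s_{i-1}$.

We claim that some $d$ with $0\le d<d_{i-1}$ satisfies
$$G(d)\le\theta\,G(d+1).\tag{3}$$
Otherwise $G(0)\ge\theta^{d_{i-1}}G(d_{i-1})\ge\theta^{d_{i-1}}$, contradicting (2). (This also shows that $d_{i-1}\ne0$.)

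Let $d_i$ be the largest such $d$, and set $H_i=G(d_i+1)$. Since (3) fails for $d_i<d<d_{i-1}$, we have
$$H_i\ge\theta^{\,d_{i-1}-d_i-1}G(d_{i-1})\ge\theta^{\,d_{i-1}-d_i-1}.$$
This proves (c) for $i$.

*Choosing the anchor.* Consider the $H_i$ anchors counted by $G(d_i+1)$. They are distinct nodes of the same length, so their sets of extensions are disjoint. Hence one of them is extended by at most $s_{i-1}/H_i$ of the anchors counted by $s_{i-1}$. Take it as $u_i$.

Since $d_i+1\le d_{i-1}$,
$$I_i=[t_{i-1}+2^{d_i},\,t_{i-1}+2^{d_i+1})\subseteq I_{i-1}.$$
Thus $s_i\le s_{i-1}/H_i$, which proves (b). By its choice, $u_i$ reaches $t_{i-1}+2^{d_i+1}=t_i+2^{d_i}$, which proves (a).

*Conclusion.* The sequence $\tau=(d_1,\dots,d_k)$ is a shape. Each $u_i$ reaches $t_i$, so $u_0,\dots,u_k$ is a path in the $\tau$-tree. The number $g_i$ of children of $u_{i-1}$ is the value $G(d_i)$ from step $i$. By (3), $g_i\le\theta H_i$.

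By (a), $u_k$ reaches $t_k+1$. It is therefore extended by a finished anchor at time $t_k$, and so $s_k\ge1$. Now (b) gives
$$g_1\cdots g_k\le\theta^kH_1\cdots H_k\le S^2.\qquad∎$$

**Proof of Lemma 4.** The trees depend adaptively on the strings $w$ and $z$. We handle this by assigning those strings according to the order in which they are needed.

*A table of random strings.* Number the nodes of $\mathcal Q$ by $\nu\in[Q]$ in the order in which they are first queried. View each $\tau$-tree as growing during the execution. An anchor at time $t_{i-1}$ joins it when an extension of length $b_{t_i}$ is first queried, just before that query is answered. Because $\mathcal A$ is orderly, its parent is already present. Give the root the empty address, and give the $a$th child to join a vertex with address $\alpha$ the address $(\alpha,a)$.

Sample in advance independent uniform strings in $\{0,1\}^\Lambda$,
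$$W[\nu,\tau,j,i]\quad\text{and}\quad Z[\nu,\tau,j,\alpha],$$
for all $\nu$, $\tau$, $j$, all $i\in[k]$, and all sequences $\alpha$ of between $1$ and $k$ positive integers.

When a run $\rho$ of positive height is first queried and receives number $\nu$, set $w^i_{\tau,j}(\rho)=W[\nu,\tau,j,i]$. When an anchor $u$ joins the $\tau$-tree of $\rho$ with address $\alpha$, set $z_{\tau,j}(u)=Z[\nu,\tau,j,\alpha]$ for all $j$. Sample the tapes independently of the table.

Algorithm 1 does not use $z_{\tau,j}(u)$ before $u$ joins this tree. Each string is taken from a previously unread entry, whose position is determined by the execution so far. So each is uniform and independent of the past, and the execution has the same distribution as with a random $f$.

*Patterns.* A *pattern* is a sequence $(a_i,g_i)_{i\in[k]}$ of integers with $1\le a_i\le g_i$ and $\prod_ig_i\le S^2$. There are at most $S^{4k}$ patterns.

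Fix $\nu$, $\tau$ and a pattern. Say that $j$ *fits* if, for all $i\in[k]$ and $a\in[g_i]$,
$$\operatorname{lev}\big(Z[\nu,\tau,j,(a_1,\dots,a_{i-1},a)]\big)\ge\operatorname{lev}\big(W[\nu,\tau,j,i]\big)\iff a=a_i.\tag{4}$$

For a given $i$, let $\lambda=\lceil\log g_i\rceil$. Then $\lambda\le\Lambda$ and $g_i\le2^\lambda<2g_i$. Consider the event that $W[\nu,\tau,j,i]$ has level exactly $\lambda$. By (1), the probability that (4) holds for all $a\in[g_i]$ is at least
$$2^{-\lambda-1}\cdot2^{-\lambda}\,(1-2^{-\lambda})^{g_i-1}\ \ge\ \frac{1}{2e\,4^{\lambda}}\ \ge\ \frac1{24g_i^2}.$$
Here we used $(1-1/N)^{N-1}\ge1/e$ for $N=2^\lambda\ge2$. When $\lambda=0$ we have $g_i=1$, and the last factor on the left is $1$.

Different values of $i$ involve disjoint entries of the table. As $24^k\le\theta^k=S$, each $j$ therefore fits with probability at least $24^{-k}S^{-4}\ge S^{-5}$. Different values of $j$ are independent, so the probability that none of the $K=S^6$ values fits is at most $e^{-S}$.

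There are at most $S^h$ choices of $\nu$ and at most $S$ shapes. Moreover, $h+1+4k\le2kh=\log S$ and $S\ge2^{28}$. By a union bound, the probability that some choice of $\nu$, $\tau$ and pattern has no fitting $j$ is at most
$$S^{h+1+4k}e^{-S}\le2^{(\log S)^2}e^{-S}<1/100.$$

*From patterns to paths.* Suppose that every choice has a fitting $j$. This is a property of the table alone, so we may apply it to a path chosen after the execution ends.

Take any thin path $u_0,\dots,u_k$, and let $(a_1,\dots,a_k)$ be the address of $u_k$. Together with the final numbers of children $g_i$, this gives a pattern. Let $j$ fit it. By (4), $u_i$ is the only child of $u_{i-1}$ at which $(\tau,j)$ passes. By induction on $i$, it is the only vertex at depth $i$ that is good for $j$. Hence $(\tau,j)$ is isolated along the path. ∎

**Proof of Lemma 5.** We construct a polynomial-time prover $P^*$ for a single execution with the honest verifier $V$.

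The prover receives $v_0$, and chooses $\nu\in[Q]$ and a session name $(\tau,j)$ uniformly at random. It runs $\mathcal A$, sampling the values of $f$ as they are needed, with one exception. If $\rho$ is the $\nu$th node queried, it does not sample $r_{\tau,j}(\rho)$. It gives up if there is no such node or if $\rho$ is a run of height $0$. Otherwise it uses $v_0$ as the first message of session $(\tau,j)$ in $\rho$, and continues as follows.

Whenever a vertex $u$ that is good for $j$ joins the $\tau$-tree of $\rho$, say at depth $i$:

- If such a vertex has already joined at depth $i$, then $P^*$ gives up.
- Otherwise, $P^*$ sends to $V$ the session's $i$th prover message in $u$. If $i<k$, it stores the reply $v_i$. If $i=k$, it stops.

Note that $P^*$ can tell whether a vertex is good, since this depends only on the strings $w$ and $z$.

The parent of a good vertex is the root or an earlier good vertex. So until $P^*$ stops or gives up, the good vertices form a path $u_1,\dots,u_i$, and the messages sent to $V$ are exactly the session's prover messages in $u_i$.

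Now consider a query that asks for this session's message at a time $t_i$, with $1\le i<k$. If the session is not awake, its message is $\bot$. If it is awake, the query extends a good vertex at depth $i$, which must be $u_i$. The correct message is then the stored $v_i$. The session's decision is needed only once a good vertex has joined at depth $k$, and by then $P^*$ has stopped.

We may therefore couple $P^*$ with an ordinary execution of $\mathcal A$, by identifying the tape of $V$ with $r_{\tau,j}(\rho)$. The two agree until $P^*$ stops or gives up, and the ordinary execution is independent of the choice of $(\nu,\tau,j)$. If that choice names an accepted isolated session of the ordinary execution, then $P^*$ never gives up, and $V$ accepts.

There are at most $QS^7$ choices. Hence
$$\Pr[\text{some run has an accepted isolated session}]\le QS^7\cdot\Pr[V\text{ accepts }P^*].$$
For $x\notin L$ the right-hand side is negligible, because $Q$ and $S$ are polynomially bounded. ∎

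**Proof of Theorem 3.** Suppose that $\mathcal A$ finishes and that the event of Lemma 4 holds. By Lemmas 2 and 3, some $\tau$-tree has a thin path $u_0,\dots,u_k$ such that $u_k$ reaches $t_k+1$. Some session $(\tau,j)$ is isolated along this path.

Take $y'\in\mathcal Q$ of length $b_{t_k+1}$ extending $u_k$, and let $y$ be its prefix of length $b_{t_k}$. Then $y$ also extends $u_k$, so the session is awake at $y$. Since $y$ is a proper prefix of $y'$ and $\mathcal A$ is orderly, $y$ was not answered with **halt**. By Algorithm 1, the session is therefore accepted.

The event of Lemma 4 fails with probability at most $1/100$. By Lemma 5, an accepted isolated session exists with negligible probability. The result follows. ∎

### A.3 Proofs for Section 5

**Proof of Theorem 4.** It suffices to decide $L$ on all large input lengths.

*Parameters.* Put $\beta=(\log M)/(14k)$ and $h=\lfloor\beta\rfloor$. The hypothesis implies $\log M\ge200k$, so $\beta>14$ and $h\ge14$. We have $S^7=2^{14kh}\le M$. Thus $S$ is polynomially bounded, and $V_f$ uses at most $M$ sessions. Moreover,
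$$\log T\le\frac{(14k\beta)^2}{200k}=0.98\,k\beta^2\le2k(\beta-1)(\beta-3)\le2kh(h-2)=\log S^{h-2}.$$
So $Q=22TS$ is polynomially bounded and satisfies $Q\le S^h$.

*The decision procedure.* Let $\mathcal A$ run $\mathrm{Sim}$ on $x$ for at most $10T$ steps. To answer a query of $\mathrm{Sim}$, it queries the prefixes of the corresponding node in increasing order, stopping at the first **halt**. If $\mathrm{Sim}$ outputs a well-formed view in time, $\mathcal A$ treats that view as one further query.

Then $\mathcal A$ is orderly, and
$$|\mathcal Q|\le(10T+1)(R+1)\le Q.$$
Our procedure runs $\mathcal A$ with a uniformly random $f$, sampled as needed, and accepts if $\mathcal A$ finishes. This takes polynomial time.

*Inputs outside $L$.* By Theorem 3, the procedure accepts with probability at most $1/100+\operatorname{negl}(n)<1/3$.

*Inputs in $L$.* Encode nodes injectively as strings of a fixed polynomial length. Let $\mathcal F$ be a $Q$-wise independent family of functions, with the required domain and range, computed by circuits of polynomial size. For example, we may take polynomials of degree less than $Q$ over a sufficiently large field of characteristic two, and truncate their outputs.

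Both our procedure and the real interaction evaluate $f$ on at most $Q$ nodes. Their distributions are therefore unchanged if we draw $f$ from $\mathcal F$.

For each $f\in\mathcal F$, the verifier $V_f$ is an $M$-session verifier of polynomial size. Let $D_f$ be the polynomial-size circuit that accepts a view exactly when it is a node of length $R$ that $V_f$ answers with **done**. By Definition 1, for all large $n$:

- $\mathrm{Sim}$ exceeds $10T$ steps with probability at most $1/10$, by Markov's inequality.
- The probabilities that $D_f$ accepts the simulated view and the real view differ by a negligible amount.

These bounds hold uniformly over $x\in L$ and $f\in\mathcal F$. Otherwise, choosing a worst pair $(x,f)$ at each length would contradict Definition 1.

If $\mathrm{Sim}$ stops in time and $D_f$ accepts its output, then $\mathcal A$ finishes. Averaging over $f$ and applying Lemma 1, the procedure accepts with probability at least $9/10-\operatorname{negl}(n)>2/3$. Hence $L\in\mathrm{BPP}$. ∎

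**Proof of Corollary 1.** Let $M=\lceil n^\delta\rceil$. Choose an integer $c$ such that $T=n^c$ bounds both $M$ and the simulator's expected time for large $n$. Since $k=o(\log n)$,
$$\frac{(\log M)^2}{200k}\ge\frac{\delta^2(\log n)^2}{200k}\ge c\log n$$
for all large $n$. Apply Theorem 4. ∎

**Proof of Corollary 2.** Choose integers $a,c\ge1$ such that $k\le a\log n$ for large $n$, and such that the simulation has degree $c$. Let $M=n^{400ac}$ and $T=(nM)^c$. Then $M\le T\le M^{2c}$, while
$$\frac{\log M}{200k}\ge\frac{400ac\log n}{200a\log n}=2c.$$
Apply Theorem 4. ∎

**Proof of Corollary 3.** If the limit is infinite, Theorem 2 provides the protocols. If it is finite, then $k=O(\log n)$. By Corollary 2, such protocols for all of NP would imply $\mathrm{NP}\subseteq\mathrm{BPP}$, contrary to assumption. ∎
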